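\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\N{\mathbb{N}}
\def\C{\mathcal{C}}
\def\U{\mathcal{U}}
\def\X{\mathcal{X}}
\def\Z{\mathcal{Z}}
\def\m{\mathfrak{m}}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{Coker}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\curv}{curv}

\begin{document}

\title{\bf Degenerations and Brauer--Thrall theorems\\ for extension-closed subcategories}
\author{Claude}
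\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a one-parameter family of modules is a degeneration exactly when the indecomposable summands of its thickened fibers have bounded length.
We deduce the first Brauer--Thrall theorem for every extension-closed subcategory of modules over an Artin algebra and, for algebras over a field, the inductive step of the second.
In particular, CM-bounded Artin algebras are CM-finite, which answers a question of X.-W.~Chen.
We also prove the first Brauer--Thrall theorem for totally reflexive modules over all non-Gorenstein local rings.
\end{abstract}

\section{Introduction}

Let $\Lambda$ be an Artin algebra and let $\md(\Lambda)$ be the category of finitely generated left $\Lambda$-modules.
The first Brauer--Thrall conjecture, proved by Roiter \cite{Ro} and Auslander \cite{A1}, says that if the indecomposable modules have bounded length, then there are only finitely many of them.
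Smal\o\ \cite{Sm} proved the inductive step of the second conjecture: infinitely many indecomposable modules of one length give rise to infinitely many in each of infinitely many lengths.
Here and below, modules are counted up to isomorphism.
Results of this kind are also known for subcategories that are functorially finite and closed under extensions, where the almost split sequences of \cite{AS} are available, for subcategories closed under submodules \cite{Ri2}, and for constructible subcategories \cite{Sc}.

However, a subcategory defined by infinitely many homological conditions need not be of any of these types.
The main example is the category of Gorenstein projective modules.
One calls $\Lambda$ \emph{CM-finite} if it has only finitely many indecomposable finitely generated Gorenstein projective modules, and \emph{CM-bounded} if their lengths are bounded.
Whether CM-bounded implies CM-finite is one of the open problems listed by Chen \cite{Ch}.
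The answer is known to be positive for virtually Gorenstein algebras, where the category is functorially finite; see \cite{Be}.

Over a commutative local ring these modules are called totally reflexive.
If the ring is not Gorenstein and has a non-free one, then the category is not contravariantly finite and has infinitely many indecomposable objects \cite{CPST}.
This led to the question of whether the Brauer--Thrall statements hold for it.
They were established in \cite{CJRSW} for rings with $\m^3=0$ that have exact zero divisors, and in \cite{CGT} for certain rings of higher dimension.

Our approach uses Yoshino's description of degenerations \cite{Y2,Y3}.
Suppose that $\Lambda$ is a finite algebra over an artinian local ring $k$.
A one-parameter family is a finitely generated $\Lambda[[t]]$-module $Q$ on which $t$ is a non-zero divisor.
It is a degeneration if its generic fiber $Q_t=Q[1/t]$ is extended from a $\Lambda$-module.
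We compare the following conditions.
\begin{itemize}
\item[(1)] $Q$ is a degeneration.
\item[(2)] There is a module $M$ such that each $Q/t^mQ$ is a direct sum of copies of $M$ and a module of bounded length.
\item[(3)] The indecomposable summands of the $\Lambda$-modules $Q/t^mQ$ have bounded length.
\end{itemize}
The implication $(1)\Rightarrow(2)$ is essentially contained in Zwara's work \cite{Z} and in Ringel's ladder construction \cite{Ri1}.
What we need is $(3)\Rightarrow(1)$.
It is useful because $Q/t^mQ$ is an iterated self-extension of $Q/tQ$, and so lies in every extension-closed subcategory that contains this single module.

Let $\C\subseteq\md(\Lambda)$ be any full subcategory closed under extensions and direct summands.
We prove the following.
\begin{itemize}
\item The conditions (1), (2) and (3) are equivalent (Theorem \ref{criterion}).
\item If the indecomposable modules in $\C$ have bounded length, then there are only finitely many of them (Theorem \ref{BT}).
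In particular, every CM-bounded Artin algebra is CM-finite (Corollary \ref{Chen}).
\item If $k$ is a field and $\C$ has infinitely many indecomposable modules of one dimension, then it has infinitely many in each of infinitely many dimensions (Theorem \ref{BT}).
\item If a commutative noetherian local ring is not a complete intersection and has a non-free totally reflexive module, then it has indecomposable ones with arbitrarily many generators (Theorem \ref{local}).
\end{itemize}
The last result needs a separate argument, since the second one fails in positive Krull dimension (Example \ref{Ainfty}).
That argument also gives the second Brauer--Thrall statement when the residue field is infinite and some non-free totally reflexive module has Betti numbers of slow growth.
We do not prove the second statement without a growth condition.

Sections 2 and 3 collect facts on degenerations and base change.
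The criterion is proved in Section 4, and Sections 5 and 6 treat Artin algebras and local rings respectively.

\section{Review of degenerations}

In Sections 2--5, $k$ is a commutative artinian local ring whose maximal ideal is generated by one element $p$, with $p=0$ if $k$ is a field.
We put $\kappa=k/pk$, and $\Lambda$ is a module-finite $k$-algebra.
By Cohen's structure theorem, every connected Artin algebra arises in this way.
Lengths are taken over the base ring.
The length over $k$ and the length over $\Lambda$ bound each other, so the choice does not affect boundedness.
We write $[M,N]$ for the length of $\Hom(M,N)$.

We call $k\to k'$ \emph{unramified} if $k'$ is a local ring, flat over $k$, with maximal ideal $pk'$.
Such a base change preserves lengths and commutes with $\Hom$.
An example is $k\to k((t))$.

\begin{lemma}\label{ND}
Let $k\to k'$ be unramified and let $M,N\in\md(\Lambda)$.
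If $M\otimes_kk'\cong N\otimes_kk'$, then $M\cong N$.
\end{lemma}

\begin{proof}
We have $[X,M]=[X,N]$ for all $X\in\md(\Lambda)$.
By a theorem of Auslander, this implies $M\cong N$; see \cite{Bo1}.
\end{proof}

\begin{defn}
A \emph{deformation} of $G\in\md(\Lambda)$ is a finitely generated $\Lambda[[t]]$-module $Q$ such that $t$ is a non-zero divisor on $Q$ and $Q/tQ\cong G$.
It is a \emph{degeneration} of $M\in\md(\Lambda)$ to $G$ if moreover $Q_t\cong M((t))$ as $\Lambda((t))$-modules.
\end{defn}

When $k$ is a field, this is the definition of \cite{Y2} and \cite[Definition 2.1]{Y3} with the valuation ring $k[[t]]$.

Let $H$ be a finitely generated $k[[t]]$-module.
Then
\[
\length_{k((t))}H_t=\length_k(H/tH)-\length_k(0:_Ht),
\]
because both sides are additive and they agree on $\kappa[[t]]$-modules.
In particular $Q_t$ and $G$ have the same length.

\begin{lemma}\label{semicont}
Let $Q,Q'$ be deformations of $G,G'$.
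Then $[Q_t,Q'_t]\le[G,G']$, and the following are equivalent.
\begin{itemize}
\item[$(a)$] $[Q_t,Q'_t]=[G,G']$.
\item[$(b)$] Every homomorphism $G\to G'$ lifts to a homomorphism $Q\to Q'$.
\item[$(c)$] $t$ is a non-zero divisor on $\Ext^1_{\Lambda[[t]]}(Q,Q')$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $H=\Hom_{\Lambda[[t]]}(Q,Q')$.
Then $t$ is a non-zero divisor on $H$, so $H/tH$ has length $[Q_t,Q'_t]$.
All assertions follow from the exact sequence
\[
0\to H/tH\to\Hom_\Lambda(G,G')\to\Ext^1_{\Lambda[[t]]}(Q,Q')\xrightarrow{\ t\ }\Ext^1_{\Lambda[[t]]}(Q,Q').\qedhere
\]
\end{proof}

The next lemma is a version of \cite[Lemma 1.2]{Bo2}.

\begin{lemma}\label{rigid}
Let $Q$ be a degeneration of $M$ to $G$.
If every endomorphism of $G$ lifts to $Q$, then $M\cong G$.
\end{lemma}

\begin{proof}
By Lemma \ref{semicont},
\[
[G,G]=[Q_t,Q_t]=[M((t)),Q_t]\le[M,G]=[Q_t,G((t))]\le[G,G].
\]
The last inequality is therefore an equality, and the identity of $G$ lifts to a map $Q\to G[[t]]$.
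This map is bijective by Nakayama's lemma, as $t$ is a non-zero divisor on $G[[t]]$.
Hence $M((t))\cong G((t))$, and Lemma \ref{ND} applies.
\end{proof}

\section{Remarks on base change}

We use an ultrapower to pass from a sequence of modules to a family.
For this technique see \cite{JL}.
Fix a non-principal ultrafilter $\U$ on $\N$.
``Almost all $i$'' means all $i$ in some member of $\U$.

\begin{rem}\label{ultra}
Let $k^*$ and $\kappa^*$ be the ultrapowers of $k$ and $\kappa$.
The ultrapower of a finitely generated $k$-module $E$ is $E\otimes_kk^*$, so $k\to k^*$ is unramified.
For a finite field extension $L/\kappa$, the ring $L\otimes_\kappa\kappa^*$ is the ultrapower of $L$, hence a field.
Thus $\kappa^*/\kappa$ is separable, and $k\to k^*$ is a regular homomorphism.
Popescu's theorem states that a regular homomorphism of noetherian rings is a filtered colimit of smooth algebras; see \cite{Sw}.
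So $k^*$ is a filtered colimit of smooth $k$-algebras.

Put $\Lambda^*=\Lambda\otimes_kk^*$.
By lifting a presentation matrix, one writes every $M\in\md(\Lambda^*)$ as the ultraproduct of $\Lambda$-modules $M_i$ of bounded length.
For such ultraproducts, $\Hom_{\Lambda^*}(M,N)$ is the ultraproduct of the modules $\Hom_\Lambda(M_i,N_i)$.
By \L o\'s's theorem, each of the following holds over $\Lambda^*$ if and only if it holds over $\Lambda$ for almost all $i$: a module has a given length, a module is indecomposable, two modules are isomorphic, a sequence is exact, a monomorphism splits.
\end{rem}

\begin{lemma}\label{arc}
Let $B$ be a smooth $k$-algebra such that $B/pB$ is a domain, and let $\beta:B\to k$ be a $k$-algebra homomorphism.
Let $k_\eta$ be the localization of $B$ at $pB$.
Then there is a $k$-algebra homomorphism $\varphi:B\to k[[t]]$ which reduces to $\beta$ modulo $t$ and extends to an unramified map $k_\eta\to k((t))$.
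\end{lemma}

\begin{proof}
By smoothness, the completion of $B$ along $\ker\beta$ is $k[[u_1,\dots,u_s]]$ for some $u_1,\dots,u_s\in\ker\beta$, where $s=\dim B/pB$.
The field $\kappa((t))$ has infinite transcendence degree over $\kappa$ \cite{MS}.
So we may send the $u_l$ to elements of $tk[[t]]$ whose images in $\kappa[[t]]$ are algebraically independent.
This defines $\varphi$.

The image of $B/pB$ in $\kappa[[t]]$ has transcendence degree at least $s$.
Hence $B/pB\to\kappa[[t]]$ is injective, and $\varphi$ extends to a local map $k_\eta\to k((t))$.
Both rings are flat over $k$, and modulo the nilpotent element $p$ the map is a field extension.
It is therefore flat.
\end{proof}

\section{Conditions for degeneration}

This section is devoted to the following criterion.

\begin{thm}\label{criterion}
Let $Q$ be a deformation of $G$, and regard $Y_m=Q/t^mQ$ as a $\Lambda$-module for $m\ge1$.
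The following are equivalent.
\begin{itemize}
\item[$(1)$] $Q$ is a degeneration.
\item[$(2)$] There are $M\in\md(\Lambda)$ and $c\ge0$ such that, for all $m>c$, we have $Y_m\cong M^{m-c}\oplus C_m$ with $\length C_m=c\cdot\length G$.
\item[$(3)$] There is an integer $n$ such that every indecomposable summand of every $Y_m$ has length at most $n$.
\end{itemize}
\end{thm}

Recall that a map $h:A\to A'$ in $\md(\Lambda)$ is \emph{radical} if $vhu$ is not invertible for any indecomposable $Z$ and any maps $u:Z\to A$ and $v:A'\to Z$.
We use the Harada--Sai lemma \cite[Chapter VI]{ARS} in the following form.
If $N=2^n-1$, then any composite of $N$ radical maps between modules whose indecomposable summands have length at most $n$ is zero.

The first lemma carries direct summands of $Y_m$ to the generic fiber.

\begin{lemma}\label{lift}
Let $Z\in\md(\Lambda)$ be indecomposable.
Choose $a\ge0$ so that $t^a$ kills the $t$-power torsion of the finitely generated $k[[t]]$-modules
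\[
\Ext^1_{\Lambda[[t]]}(Z[[t]],Q)\quad\text{and}\quad\Ext^1_{\Lambda[[t]]}(Q,Z[[t]]).
\]
Let $f\in\End_{\Lambda[[t]]}(Q)$.
Suppose that for some $m$ there are $\Lambda$-linear maps $u:Z\to Y_m$ and $v:Y_m\to Z$ such that $v\circ t^{2a}f\circ u$ is invertible.
Then there are $\Lambda((t))$-linear maps $\tilde u$ and $\tilde v$ for which the composite
\[
Z((t))\xrightarrow{\ \tilde u\ }Q_t\xrightarrow{\ f\ }Q_t\xrightarrow{\ \tilde v\ }Z((t))
\]
is invertible.
\end{lemma}

\begin{proof}
Extend $u$ to a $\Lambda[[t]]$-linear map $u':Z[[t]]\to Y_m$.
The obstruction to lifting $u'$ to $Q$ is an element of $\Ext^1(Z[[t]],Q)$ killed by $t^m$.
Hence $t^au'$ lifts to a map $\tilde u:Z[[t]]\to Q$.

Next define
\[
v':Y_m\to Z[[t]]/t^mZ[[t]],\qquad v'(y)=\sum_{j=0}^{m-1}v(t^{m-1-j}y)\,t^j .
\]
This map is $\Lambda[[t]]$-linear, and the coefficient of $t^{m-1}$ in $v'(y)$ is $v(y)$.
As before, $t^av'$ lifts to a map $\tilde v:Q\to Z[[t]]$.

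Write $\tilde vf\tilde u=\sum_jg_jt^j$ with $g_j\in\End_\Lambda(Z)$.
Reducing modulo $t^m$ gives $g_{m-1}=v\circ t^{2a}f\circ u$.
The ring $\End_\Lambda(Z)$ is local with nilpotent radical, so $D=\End_\Lambda(Z)/\rad\End_\Lambda(Z)$ is a division ring.
Since $g_{m-1}$ is invertible, $\tilde vf\tilde u$ has non-zero image in the division ring $D((t))$.
The kernel of $\End_\Lambda(Z)((t))\to D((t))$ is nilpotent, so $\tilde vf\tilde u$ is invertible in $\End_\Lambda(Z)((t))$.
\end{proof}

The integer $a$ depends on $Z$, so the lemma can be applied uniformly only to finitely many modules.
The next lemma provides such a finite set.
Its proof bounds the length of $Y_m$ over its endomorphism ring, an invariant studied by Crawley-Boevey \cite{CB}.

\begin{lemma}\label{types}
Assume condition $(3)$, and put $N=2^n-1$ and $r=\length G$.
Then each $Y_m$ has at most $rN$ non-isomorphic indecomposable summands.
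\end{lemma}

\begin{proof}
Let $Y=Y_m$, $\Gamma=\End_\Lambda(Y)$ and $J=\rad\Gamma$.
Then $J^N=0$, and $t$ is a nilpotent element of $\Gamma$.

On a $k[t]$-module of finite length over $k$, the kernel and the cokernel of $t$ have the same length.
This length cannot increase on passing to a submodule or to a quotient.
It equals $r$ for $Y$, so it is at most $r$ for every subquotient of $Y$.

Each layer $J^iY/J^{i+1}Y$ is a semisimple $\Gamma$-module, and $t$ has a non-zero kernel on each of its simple summands.
So each layer has at most $r$ simple summands, and $Y$ has at most $rN$ composition factors over $\Gamma$.
Since $Y$ is a faithful $\Gamma$-module, every simple $\Gamma$-module is among them.
The simple $\Gamma$-modules correspond bijectively to the isomorphism classes of indecomposable summands of $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
$(1)\Rightarrow(2)$:
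Choose an identification $Q_t=M((t))$ with $M[[t]]\subseteq Q\subseteq t^{-c}M[[t]]$.
Let $W=\bigoplus_{0\le j<m-c}Mt^j$.
Taking the coefficients of $t^j$ for $0\le j<m-c$ defines a $\Lambda$-linear map $Q\to W$.
It is the identity on $W$ and kills $t^mQ\subseteq t^{m-c}M[[t]]$.
Thus $W\cong M^{m-c}$ is a summand of $Y_m$.
The length of the complement follows from $\length M=\length G$.

\medskip
$(2)\Rightarrow(3)$ follows from the Krull--Schmidt theorem.

\medskip
$(3)\Rightarrow(1)$:
Write $Q_t=M((t))\oplus X$, where $X$ has no non-zero summand of the form $Z((t))$.
We assume $X\ne0$ and derive a contradiction.
Let $e\in\End(Q_t)$ be the projection onto $X$, and choose $b$ so that $f=t^be$ maps $Q$ into itself.

Let $\Z$ be the set of isomorphism classes of indecomposable modules that are summands of $Y_m$ for all sufficiently large $m$.
By Lemma \ref{types}, $\Z$ is finite.
Choose one integer $a$ that serves in Lemma \ref{lift} for all $Z\in\Z$, and put $g=t^{2a}f$.
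For $m\le m'$, let $\iota_{m,m'}:Y_m\to Y_{m'}$ be multiplication by $t^{m'-m}$.
These maps are injective and commute with $g$.

We claim that for each $m$ there is $m'>m$ such that $\iota_{m,m'}\circ g$ is radical.
The module $Y_m$ has finitely many indecomposable summands.
So we can choose $m'$ such that each of them that is not in $\Z$ fails to be a summand of some $Y_l$ with $m<l<m'$.
Suppose that $v\circ\iota_{m,m'}\circ g\circ u$ is invertible for an indecomposable $Z$ and maps $u:Z\to Y_m$, $v:Y_{m'}\to Z$.
Since $\iota_{m,m'}$ factors through $Y_l$, the module $Z$ is a summand of $Y_l$ for all $m\le l\le m'$.
Hence $Z\in\Z$.
Apply Lemma \ref{lift} to $u$ and $v\circ\iota_{m,m'}$.
As $f$ factors through $X$ over $\Lambda((t))$, we find that $Z((t))$ is a summand of $X$.
This is excluded, and the claim follows.

Starting from any $m$ and applying the claim $N=2^n-1$ times, we obtain an integer $m''$ such that $\iota_{m,m''}\circ g^N$ is a composite of $N$ radical maps.
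This composite is zero, and $\iota_{m,m''}$ is injective.
Thus $g^N$ vanishes on $Y_m$ for every $m$, and so $g^N(Q)\subseteq\bigcap_mt^mQ=0$.
But $g^N=t^{(2a+b)N}e\ne0$.
\end{proof}

\section{The case of Artin algebras}

We now prove the Brauer--Thrall theorems for extension-closed subcategories.

\begin{thm}\label{BT}
Let $\Lambda$ be an Artin algebra, and let $\C$ be a full subcategory of $\md(\Lambda)$ closed under extensions and direct summands.
\begin{itemize}
\item[$(1)$] If the indecomposable modules in $\C$ have bounded length, then there are only finitely many of them.
\item[$(2)$] Suppose that $\Lambda$ is a finite-dimensional algebra over a field, and that $\C$ contains infinitely many indecomposable modules of some dimension $d$.
Then there are infinitely many integers $\ell$ such that $\C$ contains infinitely many indecomposable modules of dimension $\ell$.
\end{itemize}
\end{thm}

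To apply Theorem \ref{criterion}, we have to construct a deformation that is not a degeneration.

\begin{prop}\label{family}
Let $G_1,G_2,\dots$ be pairwise non-isomorphic $\Lambda$-modules with the same underlying finitely generated $k$-module $E$, and let $G\in\md(\Lambda^*)$ be their ultraproduct.
Then $G$ has a deformation $Q$ over $\Lambda^*[[t]]$ which is not a degeneration.

If $k$ is a field, then $Q$ can be chosen so that, for every $Z\in\md(\Lambda)$ and $Z^*=Z\otimes_kk^*$,
\begin{equation}\label{generic}
[Z^*((t)),Q_t]=[Z^*,G]\quad\text{and}\quad[Q_t,Z^*((t))]=[G,Z^*].
\end{equation}
\end{prop}

\begin{proof}
The module $G$ is $E\otimes_kk^*$, with an action given by a homomorphism $\Lambda\to\End_k(E)\otimes_kk^*$.
Choose generators $f_1,\dots,f_h$ of the $k^*$-module $\End_{\Lambda^*}(G)$.
These are finitely many data subject to finitely many equations.
By Remark \ref{ultra}, there are therefore
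\begin{itemize}
\item a smooth $k$-algebra $B$ with a homomorphism $\beta:B\to k^*$,
\item a $\Lambda\otimes_kB$-module structure on $\X=E\otimes_kB$, and
\item endomorphisms $\tilde f_1,\dots,\tilde f_h$ of $\X$,
\end{itemize}
such that $\X$ and the $\tilde f_l$ specialize along $\beta$ to $G$ and the $f_l$.
We may assume that $B$ is connected.
If $k$ is a field, we may also assume that $\beta$ is injective.
Indeed, the fraction field of $\beta(B)$ is separable over $k$, so $\beta(B)$ becomes smooth after inverting one non-zero element.

Since $B$ is finitely presented, $\beta$ is induced by $k$-algebra homomorphisms $\beta_i:B\to k$, defined for almost all $i$.
For almost all $i$, the module $\X$ specializes along $\beta_i$ to $G_i$, and the $\tilde f_l$ specialize to generators of $\End_\Lambda(G_i)$.
We consider only such $i$.

The $\kappa$-algebra $B/pB$ is smooth and connected and has a rational point, so it is geometrically integral.
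Hence Lemma \ref{arc} applies to the $k^*$-algebra $B^*=B\otimes_kk^*$.
Let $k_\eta$ be the localization of $B^*$ at $pB^*$, and put $\X_\eta=\X\otimes_Bk_\eta$.

We claim that $\X_\eta$ is not of the form $M\otimes_{k^*}k_\eta$ with $M\in\md(\Lambda^*)$.
Suppose that it is.
Lemma \ref{arc}, applied to the point $B^*\to k^*$ defined by $\beta_i$, gives a map $\varphi_i:B^*\to k^*[[t]]$.
The base change of $\X$ along $\varphi_i$ is a deformation of $G_i\otimes_kk^*$ with generic fiber
\[
\X_\eta\otimes_{k_\eta}k^*((t))\cong M((t)).
\]
The $\tilde f_l$ show that every endomorphism of $G_i\otimes_kk^*$ lifts to this deformation.
By Lemma \ref{rigid}, $G_i\otimes_kk^*\cong M$.
This holds for infinitely many $i$, which contradicts Lemma \ref{ND}.
The claim is proved.

Now apply Lemma \ref{arc} to the point $B^*\to k^*$ defined by $\beta$.
Let $Q$ be the base change of $\X$ along the resulting map $\varphi:B^*\to k^*[[t]]$.
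It is a deformation of $G$.
If $Q_t\cong M((t))$, then Lemma \ref{ND} for $k_\eta\to k^*((t))$ gives $\X_\eta\cong M\otimes_{k^*}k_\eta$, contrary to the claim.
So $Q$ is not a degeneration.

Finally, let $k$ be a field and let $K$ be the fraction field of $B$.
Both $\beta$ and $\varphi|_B$ are injective.
Thus $G$ and $Q_t$ are both obtained from $\X\otimes_BK$ by extensions of the field $K$, and (\ref{generic}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BT}]
For (1) we may assume that $\Lambda$ is connected, so in both parts we are in the setting of Section 2.
Suppose that $\C$ contains pairwise non-isomorphic modules $G_1,G_2,\dots$ of the same length $d$, and let $n\ge d$.
It suffices to find an indecomposable module in $\C$ of some length $\ell>n$ and, if $k$ is a field, infinitely many of that length.

There are only finitely many $k$-modules of length $d$, because $k$ is a principal ideal ring.
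After passing to a subsequence, we may therefore take $G$ and $Q$ as in Proposition \ref{family}.
By Theorem \ref{criterion}, applied over $k^*$, some $Y=Q/t^mQ$ has an indecomposable summand $Z'$ of length $\ell>n$.

Write $Y$ and $Z'$ as ultraproducts of $\Lambda$-modules $Y^{(i)}$ and $Z_i$.
The module $Y$ has a filtration with $m$ factors, each isomorphic to $G$.
By Remark \ref{ultra}, for almost all $i$ the module $Y^{(i)}$ is an iterated extension of copies of $G_i$, and $Z_i$ is an indecomposable summand of $Y^{(i)}$ of length $\ell$.
For these $i$ we have $Z_i\in\C$.
This proves (1).

Let $k$ be a field, and suppose that these $Z_i$ fall into finitely many isomorphism classes.
Then almost all of them are isomorphic to one module $Z$, and $Z'\cong Z^*$.
By (\ref{generic}) and Lemma \ref{semicont}, we may take $a=0$ in Lemma \ref{lift} for $Z^*$.
That lemma, with $f=1$, shows that $Z^*((t))$ is a summand of $Q_t$.
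This is impossible, since their dimensions are $\ell$ and $d<\ell$.
This proves (2).
\end{proof}

The finitely generated Gorenstein projective modules are closed under extensions and direct summands.
Hence we obtain the answer to Chen's question.

\begin{cor}\label{Chen}
Every CM-bounded Artin algebra is CM-finite.
\end{cor}

Theorem \ref{BT} applies equally to the modules of finite projective dimension, to every resolving subcategory, and to every class defined by the vanishing of $\Ext$ groups against a set of modules.
Its hypotheses cannot be dropped.

\begin{ex}
Let $\Lambda$ be the Kronecker algebra over an infinite field.
The direct sums of indecomposable modules of dimension vector $(1,1)$ form a subcategory with infinitely many indecomposable objects of bounded length.
So closure under extensions is needed in (1).
The preprojective modules form an extension-closed subcategory with infinitely many indecomposable objects, but at most one in each dimension.
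So the existence of a first infinite family has to be assumed in (2).
\end{ex}

\begin{ex}\label{Ainfty}
Let $R=\mathbb{C}[[x,y]]/(x^2)$.
Its indecomposable Cohen--Macaulay modules are $R$, $R/xR$ and the ideals $(x,y^n)$ for $n\ge1$ \cite{BGS}.
They are infinite in number, and each is generated by at most two elements.
Thus (1) fails for noetherian algebras if length is replaced by the number of generators.
\end{ex}

\section{The case of local rings}

From now on $(R,\m,k)$ is a commutative noetherian local ring with residue field $k$, and $(-)^\vee=\Hom_R(-,R)$.
A complex $T$ of finitely generated free modules is \emph{totally acyclic} if $T$ and $T^\vee$ are exact, and \emph{minimal} if $\partial T\subseteq\m T$.
A module is \emph{totally reflexive} if it is the cokernel of a differential in a totally acyclic complex.
We write $\mu(M)$ for the minimal number of generators of $M$, $\beta_n(M)$ for its Betti numbers, and $\curv M=\limsup_n\beta_n(M)^{1/n}$.

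Our aim is to show that the behavior in Example \ref{Ainfty} is confined to complete intersections.

\begin{thm}\label{local}
Suppose that $R$ is not a complete intersection, for instance that $R$ is not Gorenstein.
Let $G$ be a non-free totally reflexive $R$-module.
\begin{itemize}
\item[$(1)$] There are indecomposable totally reflexive $R$-modules $M$ with $\mu(M)$ arbitrarily large.
\item[$(2)$] Suppose that $k$ is infinite and that
\[
\max\{\curv G,\ \curv G^\vee\}<\curv k\qquad\text{or}\qquad(\curv G)^2<\curv k.
\]
Then for infinitely many $n$ there are at least $|k|$ non-isomorphic indecomposable totally reflexive modules $M$ with $\mu(M)=n$.
\end{itemize}
\end{thm}

We construct families explicitly and distinguish their members by the action of the homotopy Lie algebra of $R$.
We use the following facts from \cite[\S\S6.3, 7.1, 8.2]{Av}.
\begin{itemize}
\item[(i)] The acyclic closure $F=R\langle X\rangle$ of $k$ is a minimal free resolution of $k$ and a graded-commutative DG algebra.
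Let $X_j$ be the set of variables of degree $j\ge1$, and put $\varepsilon_j=|X_j|$.
\item[(ii)] For each $x\in X_j$ there is an $R$-linear chain derivation $\theta_x$ of $F$, of degree $-j$, with $\theta_x(x')=\delta_{xx'}$ for $x'\in X_j$.
\item[(iii)] If $R$ is not a complete intersection, then $\curv k>1$.
\end{itemize}
By (i),
\[
\sum_n\beta_n(k)z^n=\prod_{j\ \mathrm{odd}}(1+z^j)^{\varepsilon_j}\prod_{j\ \mathrm{even}}(1-z^j)^{-\varepsilon_j}.
\]
For $0<z<1$, this product converges if and only if $\sum\varepsilon_jz^j$ does.
So if $R$ is not a complete intersection, then
\begin{equation}\label{growth}
\limsup_j\varepsilon_j^{1/j}=\curv k>1 .
\end{equation}

Let $C$ be a minimal complex of finitely generated free modules that is bounded below, and put $\bar C=C\otimes_Rk$.
Then $H(C\otimes_RF)=\bar C$, and $1\otimes\theta_x$ acts on this homology.
In this way the $k$-vector space $\pi_j$ with basis $\{\theta_x\mid x\in X_j\}$ acts on $\bar C$ by operators of degree $-j$.
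The action is natural for chain maps.

\begin{lemma}\label{action}
\begin{itemize}
\item[$(1)$] For two such complexes $C,C'$ and $\theta\in\pi_j$, the action on $\overline{C\otimes_RC'}=\bar C\otimes_k\bar C'$ is given by
\[
\theta(c\otimes c')=\theta c\otimes c'+(-1)^{j|c|}\,c\otimes\theta c'.
\]
\item[$(2)$] The map $\pi_j\to\Hom_k(\bar F_j,\bar F_0)$ is injective.
\end{itemize}
\end{lemma}

\begin{proof}
The product of $F$ gives a chain map $(C\otimes F)\otimes(C'\otimes F)\to C\otimes C'\otimes F$ compatible with the augmentations.
So (1) follows from the Leibniz rule for $\theta_x$.
For (2), compute $H(F\otimes F)$ by means of the quasi-isomorphism $F\otimes F\to k\otimes F$.
Under this identification $1\otimes\theta_x$ acts as $\theta_x$ modulo $\m$, and $\theta_x(x')=\delta_{xx'}$.
\end{proof}

A representation $V$ of the $s$-Kronecker quiver consists of finite-dimensional $k$-vector spaces $V_1,V_0$ and linear maps $A_1,\dots,A_s:V_1\to V_0$.
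Given $\theta_1,\dots,\theta_s\in\pi_j$ and a module $M$ with minimal free resolution $C$, we obtain such a representation
\[
K(M)=(\theta_1,\dots,\theta_s:\bar C_j\to\bar C_0).
\]
This is an additive functor of $M$, and $K(M)_0=M/\m M$.

\begin{prop}\label{Kronecker}
Let $T$ be a minimal totally acyclic complex with $T_0\ne0$.
Suppose that $j,s\ge1$ satisfy
\[
\varepsilon_j\ge\rank T_j+\rank T_{-j}+s .
\]
Then there are $\theta_1,\dots,\theta_s\in\pi_j$ and a constant $c$ with the following property.
Every representation $V$ of the $s$-Kronecker quiver is a direct summand of $K(M_V)$ for some totally reflexive module $M_V$ with $\mu(M_V)\le c\dim_kV$.
\end{prop}

\begin{proof}
Let $C=T_{\ge-j}$.
Choose $w\in\bar C_0$ and a linear form $w'$ on $\bar C_0$ with $w'(w)=1$.
The conditions
\begin{equation}\label{kill}
\theta w=0\ \text{ in }\bar C_{-j},\qquad w'\circ\theta=0\ \text{ on }\bar C_j
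\end{equation}
impose at most $\rank T_{-j}+\rank T_j$ linear equations on $\theta\in\pi_j$.
So they have linearly independent solutions $\theta_1,\dots,\theta_s$.
By Lemma \ref{action}(2), there are $y_1,\dots,y_s\in F_j$ with $\theta_a\bar y_b=\delta_{ab}$.

Given $V$, lift $V_0,V_1$ to free modules $\tilde V_0,\tilde V_1$ and each $A_b$ to a map $\tilde A_b$.
Define a minimal complex $P$, concentrated in degrees $0,\dots,j$, as follows.
In degrees less than $j$ it agrees with $F\otimes\tilde V_0$, and
\[
P_j=\tilde V_1,\qquad\partial v=\sum_b\partial y_b\otimes\tilde A_bv\quad(v\in P_j).
\]
There is a chain map $P\to F\otimes\tilde V_0$ which is the identity in degrees less than $j$ and sends $v\in P_j$ to $\sum_by_b\otimes\tilde A_bv$.
By naturality, $\theta_a:\bar P_j=V_1\to\bar P_0=V_0$ is equal to $A_a$.

Since $P$ is a bounded minimal complex of finitely generated free modules, $T\otimes P$ is minimal and totally acyclic.
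Put
\[
M_V=\coker\bigl((T\otimes P)_1\to(T\otimes P)_0\bigr).
\]
This module is totally reflexive, and
\[
\mu(M_V)=\sum_{i=0}^j\rank T_{-i}\cdot\rank P_i\le c\dim_kV
\]
for a constant $c$ independent of $V$.
Its minimal free resolution $(T\otimes P)_{\ge0}$ is a quotient complex of $C\otimes P$, and the two agree in degrees $\ge0$.
Hence $K(M_V)$ consists of the maps $\theta_a:(\bar C\otimes\bar P)_j\to(\bar C\otimes\bar P)_0$.

For $i\in\{0,j\}$, define
\[
\sigma:\bar P_i\to(\bar C\otimes\bar P)_i,\qquad\sigma(v)=w\otimes v .
\]
Let $\rho:(\bar C\otimes\bar P)_i\to\bar P_i$ be $w'\otimes1$ on $\bar C_0\otimes\bar P_i$ and zero on the other components.
Then $\rho\sigma=1$.
By Lemma \ref{action}(1) and the first condition in (\ref{kill}), $\sigma$ commutes with each $\theta_a$.

To check the same for $\rho$, let $u\in\bar C_{j-i}$ and $v\in\bar P_i$ with $0\le i\le j$.
The term $\theta_au\otimes v$ lies in $\bar C_{-i}\otimes\bar P_i$.
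It is killed by $\rho$, by definition if $i>0$ and by the second condition in (\ref{kill}) if $i=0$.
The term $u\otimes\theta_av$ vanishes unless $i=j$, and in that case $\rho$ sends it to $w'(u)A_av=A_a\rho(u\otimes v)$.
Thus $\sigma$ and $\rho$ are morphisms of representations, and $V$ is a summand of $K(M_V)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
We first recall some standard facts.
A totally reflexive module $M$ without free summands is $\coker(T_1\to T_0)$ for a minimal totally acyclic complex $T=T(M)$.
This complex is spliced from the minimal free resolutions of $M$ and $M^\vee$, and it is unique up to isomorphism.
Thus $\rank T_i=\beta_i(M)$ and $\rank T_{-i-1}=\beta_i(M^\vee)$ for $i\ge0$.
If $M\ne0$, then all $T_i$ are non-zero, by Nakayama's lemma for $T$ and $T^\vee$.
The cokernels of the differentials of $T$ have no free summands.

Suppose that Proposition \ref{Kronecker} applies to some $T$ and $j$ with $s=2$.
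For $\lambda\in k$ and $n\ge1$, let $V(\lambda,n)$ be the representation given by the identity matrix and the Jordan block $J_n(\lambda)$.
These representations are indecomposable and pairwise non-isomorphic.
Write $M_{V(\lambda,n)}$ as a direct sum of indecomposable modules.
By the Krull--Schmidt theorem for representations, one summand $M(\lambda,n)$ has the property that $V(\lambda,n)$ is a summand of $K(M(\lambda,n))$.
It is totally reflexive, and
\begin{equation}\label{range}
n\le\mu(M(\lambda,n))\le2cn .
\end{equation}
Since $K(M)$ is finite-dimensional, a fixed module $M$ is isomorphic to $M(\lambda,n)$ for only finitely many $\lambda$.

\medskip
(1) Suppose that $\mu(M)\le b$ for every indecomposable totally reflexive $M$.
We may assume that $G$ is indecomposable, and we put $T=T(G)$.
As in Herzog's argument \cite{H}, each $\coker(T_{i+1}\to T_i)$ is indecomposable.
Indeed, a non-trivial decomposition of it would decompose $T$, by the uniqueness above, and hence would decompose $G$.
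Therefore $\rank T_i\le b$ for all $i$.
By (\ref{growth}), there is $j$ with $\varepsilon_j\ge2b+2$.
Then (\ref{range}) with $n>b$ gives a contradiction.

\medskip
(2) We may assume that $G$ has no free summand.
Under the first hypothesis, (\ref{growth}) gives $j$ with $\varepsilon_j\ge\beta_j(G)+\beta_{j-1}(G^\vee)+2$, and we take $T=T(G)$.
Under the second, it gives $j$ with $\varepsilon_j\ge\beta_{2j}(G)+\beta_0(G)+2$, and we take for $T$ the shift of $T(G)$ with $T_0=T(G)_j$.
In both cases Proposition \ref{Kronecker} applies with $s=2$.
For fixed $n$, the modules $M(\lambda,n)$ represent $|k|$ isomorphism classes.
By (\ref{range}), $|k|$ of these classes share one value of $\mu$, and this value is at least $n$.
\end{proof}

\begin{rem}
The growth hypothesis in Theorem \ref{local}(2) holds whenever the Betti numbers of $G$ grow at most polynomially.
This includes the modules defined by exact zero divisors.
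It also includes all totally reflexive modules over non-Gorenstein rings with $\m^3=0$, whose Betti numbers are bounded by \cite{Y1}.
The same choice of $j$ works for any prescribed $s$, so in these cases Proposition \ref{Kronecker} yields families with arbitrarily many parameters.

When the hypothesis fails, we do not know whether a first infinite family always exists.
If $R$ is a finite-dimensional algebra over a field, Theorem \ref{BT}(2) shows that this is the only remaining point.
\end{rem}

\end{document}
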